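\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\spe}{\mathrm{sp}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\pair}[1]{\langle #1\rangle}

\begin{document}

\title[Height pairings and the Hodge index theorem]{Height pairings on the product of a curve and a surface via the Hodge index theorem}
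\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of S.~Zhang's theorem that the Beilinson--Bloch height pairing exists on the product of a curve and a surface. Where the original proof uses the standard conjectures and Hodge--Lefschetz modules, ours applies the Hodge index theorem for divisors twice. The argument works for every smooth projective threefold.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec-int}

Let $B$ be the spectrum of the ring of integers of a number field, or a smooth projective curve over a field. Write $K$ for its field of rational functions, and let $X$ be a smooth projective threefold over $K$. Beilinson \cite{Be} and Bloch \cite{Bl} proposed a height pairing
$$\pair{\cdot,\cdot}:\Ch^p(X)^0\times \Ch^{4-p}(X)^0\lra \BR$$
between homologically trivial cycles. To define it, one has to extend such a cycle to a regular model so that it becomes orthogonal to all vertical cycles.

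Gross and Schoen \cite{GS95} did this for the modified diagonal on the triple product of a curve. Zhang \cite[Theorem 5.1]{Zh21} did it for all homologically trivial cycles on $X=C\times S$, where the curve $C$ and the surface $S$ have strictly semistable models. He then obtained the pairing for arbitrary $C$ and $S$ by alterations. His proof, the only one we know of, has three parts. It establishes the standard conjectures for products of a curve and a surface and for their blow-ups. It identifies the components of the bad fibers of a suitable model as such blow-ups. Finally, it invokes the local theory of \cite{Zh22}, which is built on the work of Bloch--Gillet--Soul\'e \cite{BGS} and K\"unnemann \cite{Ku98a} on bigraded Hodge--Lefschetz modules.

Our goal is to prove Zhang's theorem without any of these three parts. The essential case is that of a $1$-cycle, with closure $z$ in a strictly semistable model. By linear algebra, $z$ can be corrected as required once $z\cdot\beta=0$ for all $\beta$ in the radical of the intersection form on vertical $2$-cycles. Such a $\beta$ is a sum of \emph{divisors} on the components of the fiber. The Hodge index theorem shows that these divisors can be chosen to agree numerically wherever two components meet. They then come from one cohomology class on the whole fiber. Hence $z\cdot\beta$ can be computed on the generic fiber, where it vanishes. The product structure of $X$ serves only to provide a model.

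The paper is arranged in the order of this argument. In \S\ref{sec-vc} we prove an index theorem for vertical $2$-cycles, and in \S\ref{sec-htc} we use it to extend homologically trivial cycles over a discrete valuation ring. In \S\ref{sec-im} we recall, with proof, the known construction of a model of $C\times S$. In \S\ref{sec-hp} we deduce the main result, Theorem \ref{thm-main}, and then remove the semistability hypothesis.

Throughout, Chow groups have rational coefficients. The varieties $X$, $C$, $S$ are smooth, projective and geometrically connected, and models are flat and projective. Homological equivalence refers to the $\ell$-adic cohomology of $X_{\bar K}$, with $\ell\ne\operatorname{char}K$. Over a number field it is independent of $\ell$, by comparison with Betti cohomology. So at any given closed point of $B$ we may assume that $\ell$ is invertible.

\section{Vertical cycles}\label{sec-vc}

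In this section and the next, $R$ is a discrete valuation ring with fraction field $K$, uniformizer $\pi$ and residue field $k$. A model of a smooth $K$-variety is \emph{strictly semistable} if each point of its special fiber has a Zariski neighborhood which is smooth over $R[t_1,\dots,t_s]/(t_1\cdots t_s-\pi)$ for some $s$; see \cite[2.16]{dJ}.

Let $\CX$ be such a model of a threefold $X$, and let $L$ be an ample divisor class on $\CX$. Then $\CX$ is regular, and its special fiber $Y=\sum_i Y_i$ is reduced and connected. The components $Y_i$ and all their intersections are smooth over $k$ of the expected dimension. By a \emph{double surface} we mean a connected component of some $Y_i\cap Y_j$ with $i<j$.

A cycle is \emph{vertical} if it is supported on $Y$. We use the usual intersection numbers $\Ch^p(\CX)\times\Ch_p(Y)\to\BQ$ (\cite[\S20]{Fu}, \cite{GS90}); if $\beta$ lies on $Y_i$, then $z\cdot\beta=\deg(z|_{Y_i}\cdot\beta)$. Numerical equivalence is denoted by $\equiv$. We need two standard facts.

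\begin{enumerate}
\item[(HI)] \emph{Hodge index theorem} \cite[XIII, Corollary 7.4]{SGA6}. Let $T$ be connected, smooth and projective of dimension $m\ge2$ over a field, with an ample class $L$. If $a\in\Ch^1(T)$ and $a\cdot L^{m-1}=0$, then $a^2\cdot L^{m-2}\le0$, with equality only if $a\equiv0$.
\item[(LA)] Given a symmetric bilinear form of finite rank on a vector space, every linear form vanishing on its radical is the pairing with some vector.
\end{enumerate}

Put $V=\bigoplus_i\Ch^1(Y_i)$. Restriction to the components and summation over them give maps
$$\rho:\Ch^1(\CX)\lra V,\qquad \sigma:V\lra\Ch_2(Y),$$
and $\sigma$ is surjective. Equip $V$ with the form $(a,b)_L=\sum_i a_i\cdot b_i\cdot L$, the $i$-th term being computed on $Y_i$. For $b\in V$ and $M,N\in\Ch^1(\CX)$ we have
\begin{equation}\label{eq-L}
(b,\rho M)_L=\sigma(b)\cdot M\cdot L,\qquad (\rho M,\rho N)_L=M_K\cdot N_K\cdot L_K.
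\end{equation}
The first identity is the projection formula. The second is the constancy of intersection numbers in a flat family.

\begin{lem}\label{lem-div}
\begin{enumerate}
\item If $d_i\in\BQ$ and $\sum_i d_i=0$, then there is a vertical divisor $D$ with $D\cdot Y_i\cdot L^2=d_i$ for all $i$.
\item If $w\in V$ is orthogonal under $(\cdot,\cdot)_L$ to itself, to $\rho L$, and to every $\rho Y_i$, then $w\equiv\rho D$ for some vertical divisor $D$.
\end{enumerate}
\end{lem}

\begin{proof}
The symmetric matrix $m_{ij}=Y_i\cdot Y_j\cdot L^2$ has row sums zero because $Y$ is principal. Its quadratic form is therefore $-\sum_{i<j}m_{ij}(c_i-c_j)^2$. For $i\neq j$, the entry $m_{ij}$ is positive if $Y_i$ meets $Y_j$ and zero otherwise. As $Y$ is connected, the kernel of the matrix consists of the constant vectors. Its image thus consists of the vectors with sum zero, which is (1).

For (2), the numbers $d_i=w_i\cdot L^2$ have sum $(w,\rho L)_L=0$. Take $D$ as in (1) and put $w'=w-\rho D$. Then $w'_i\cdot L^2=0$ for every $i$, and by \eqref{eq-L},
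$$\sum_i (w_i')^2\cdot L=(w,w)_L-2(w,\rho D)_L+(\rho D,\rho D)_L=0.$$
By (HI) on the $Y_i$, every $w'_i$ is numerically trivial.
\end{proof}

For $b\in V$ and a double surface $F\subset Y_i\cap Y_j$ with $i<j$, put
$$\delta_Fb=b_i|_F-b_j|_F\in\Ch^1(F).$$
We call $b$ \emph{compatible} if $\delta_Fb\equiv0$ for all $F$. The normal bundle of $Y_i$ has class $-\sum_{j\ne i}[Y_i\cap Y_j]$. So for $a\in V$, the restriction of $\sigma(a)$ to $Y_i$ is the sum over $j\neq i$ of the $1$-cycles $a_j|_{Y_i\cap Y_j}-a_i|_{Y_i\cap Y_j}$. Intersecting with $b_i$ and summing over $i$ gives
\begin{equation}\label{eq-int}
\sigma(a)\cdot\sigma(b)=-\sum_F\delta_Fa\cdot\delta_Fb.
\end{equation}
In particular, the intersection form on $\Ch_2(Y)$ has finite rank, since the N\'eron--Severi groups of the double surfaces do.

\begin{prop}\label{prop-index}
Let $\beta\in\Ch_2(Y)$ satisfy $\beta\cdot Y_i\cdot L=0$ for all $i$. Then $\beta^2\ge0$. If $\beta^2=0$, then $\beta=\sigma(b)$ for a compatible $b\in V$.
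\end{prop}

\begin{proof}
Write $\beta=\sigma(b)$. We first modify $b$ so that each $\delta_Fb$ has degree zero. For a double surface $F\subset Y_i\cap Y_j$ with $i<j$, let $w_F\in V$ have entry $[F]$ at $i$, entry $-[F]$ at $j$, and zero elsewhere. Then
$$\sigma(w_F)=0,\qquad (b,w_F)_L=\delta_Fb\cdot L.$$
Let $W$ be the span of the $w_F$. By \eqref{eq-L}, it is orthogonal to the image of $\rho$. If $w$ lies in the radical of $(\cdot,\cdot)_L$ restricted to $W$, then Lemma \ref{lem-div}(2) gives $w\equiv\rho D$ with $D$ vertical, and so
$$(b,w)_L=(b,\rho D)_L=\beta\cdot D\cdot L=0.$$
By (LA), we can subtract an element of $W$ from $b$ to make it orthogonal to $W$. This does not change $\sigma(b)$, and now $\delta_Fb\cdot L=0$ for every $F$.

By (HI) on $F$, we have $(\delta_Fb)^2\le0$, with equality only if $\delta_Fb\equiv0$. Both assertions now follow from \eqref{eq-int}.
\end{proof}

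\begin{remark}
Lemma \ref{lem-div} is Zariski's lemma together with the familiar argument for divisors. The Hodge index theorem is applied to the components of a fiber in a similar way by Rapoport and Zink \cite{RZ} for degenerating surfaces. Proposition \ref{prop-index} is a numerical counterpart, in codimension two, of results which are deduced in \cite{BGS, Ku98a, Zh22} from the standard conjectures for all strata of $Y$.
\end{remark}

\section{Homologically trivial cycles}\label{sec-htc}

We keep the notation of \S\ref{sec-vc} and assume that $\ell$ is invertible in $R$. For a scheme over $k$ or $K$, we write $H^*$ for its geometric $\BQ_\ell$-cohomology.

\begin{lem}\label{lem-sp}
Let $z$ be the closure in $\CX$ of a homologically trivial $1$-cycle on $X$. Then $z\cdot\sigma(b)=0$ for every compatible $b\in V$.
\end{lem}

\begin{proof}
We first show, by the usual weight argument of Deligne, that the classes $\cl(b_i)$ are the restrictions of a single class $c\in H^2(Y)(1)$. The closed covering of $Y$ by the $Y_i$ has a Mayer--Vietoris spectral sequence
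$$E_1^{p,q}=\bigoplus_{i_0<\dots<i_p}H^q(Y_{i_0}\cap\dots\cap Y_{i_p})(1)\ \Longrightarrow\ H^{p+q}(Y)(1).$$
A numerically trivial divisor is homologically trivial \cite[XIII, Theorem 4.6]{SGA6}, so $d_1$ kills the element $\cl(b)\in E_1^{0,2}$. The remaining differentials on it take values in $E_2^{2,1}$ and $E_3^{3,0}$.

Choose a finitely generated subfield $k_0\subset k$ over which $Y$, the $Y_i$ and the $b_i$ are defined. The terms $E_1^{p,0}$ and $E_1^{p,1}$ are the rational Tate modules of tori and of Picard varieties over $k_0$. Spread these groups out over a normal finitely generated $\BZ[1/\ell]$-algebra with fraction field $k_0$, and let $\phi\in\Gal(\bar k_0/k_0)$ be a Frobenius element at a closed point. (If $k$ is finite, just take its Frobenius.) On a torus or an abelian variety over a finite field, Frobenius minus the identity is an isogeny. Hence $\phi-1$ is invertible on $E_1^{p,0}$ and $E_1^{p,1}$, and so on $E_2^{2,1}$ and $E_3^{3,0}$. Since $\phi$ fixes $\cl(b)$, both $d_2$ and $d_3$ kill it. Thus $c$ exists.

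Proper base change gives a specialization homomorphism of rings $\spe:H^*(Y)\to H^*(X)$, which respects Chern classes of vector bundles on $\CX$. The trace map of a flat morphism commutes with base change \cite[XVIII, Theorem 2.9]{SGA4}. As $Y$ is reduced, this gives
$$\Tr_X(\spe\, u)=\sum_i\Tr_{Y_i}(u|_{Y_i}),\qquad u\in H^6(Y)(3).$$

Write $z=\sum n_Z[Z]$ with $Z$ integral. Each $\CO_Z$ has a finite resolution by vector bundles on $\CX$. Let $e\in H^4(Y)(2)$ be the restriction of $\sum n_Z\ch_2(\CO_Z)$. The Cartier divisor $Y_i$ does not contain $Z$, so the resolution restricts on $Y_i$ to a resolution of $\CO_{Z\cap Y_i}$. On a smooth variety, $\ch_2$ of the structure sheaf of a subscheme of codimension two is its cycle class \cite[Example 15.2.16]{Fu}. Therefore $e|_{Y_i}=\cl(z|_{Y_i})$ and $\spe(e)=\cl(z_K)=0$. We conclude that
$$z\cdot\sigma(b)=\sum_i\Tr_{Y_i}\big((e\cup c)|_{Y_i}\big)=\Tr_X\big(\spe(e)\cup\spe(c)\big)=0.$$
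\end{proof}

Call a cycle of codimension $p$ on a regular model \emph{admissible} if its intersection number with every $p$-cycle in a closed fiber is zero.

\begin{prop}\label{prop-loc}
Let $z$ be a cycle of codimension $p$ on $\CX$ such that $z_K$ is homologically trivial. Then $z+v$ is admissible for some vertical cycle $v$.
\end{prop}

\begin{proof}
We may assume that $z$ is the closure of $z_K$. Then $z=0$ unless $p=1$, $2$ or $3$.

Let $p=1$. By \eqref{eq-L}, $\rho z$ is orthogonal to the image of $\rho$. Lemma \ref{lem-div}(2) gives $\rho z\equiv\rho D$ with $D$ vertical, and we take $v=-D$.

Let $p=2$. If $\beta$ lies in the radical of the intersection form on $\Ch_2(Y)$, then $\beta^2=0$ and $\beta\cdot(Y_i\cdot L)=0$ for all $i$. By Proposition \ref{prop-index} and Lemma \ref{lem-sp}, $z\cdot\beta=0$. So (LA) provides $v\in\Ch_2(Y)$ such that $v\cdot\beta=-z\cdot\beta$ for all $\beta\in\Ch_2(Y)$.

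Let $p=3$. The numbers $d_i=z\cdot Y_i$ have sum $\deg z_K=0$. With $D$ as in Lemma \ref{lem-div}(1), we take $v=-D\cdot L^2$.
\end{proof}

\section{Integral models}\label{sec-im}

We return to the base $B$ of the introduction. The following statement is a special case of a result of Hartl \cite[Proposition 2.1]{Ha}; see \cite{GS95} for products of curves. Since we need no information about the components of the fibers, one blow-up suffices. The choice of its center is taken from T.~Saito \cite[\S1]{Sa}.

\begin{prop}\label{prop-model}
If a curve $C$ and a surface $S$ have strictly semistable models $\CC$ and $\CS$ over $B$, then $C\times S$ has one too.
\end{prop}

\begin{proof}
At each of the finitely many points of $B$ where $\CC$ is not smooth, order the components $A_1,A_2,\dots$ of the fiber of $\CC$ and the components $A'_1,A'_2,\dots$ of the fiber of $\CS$. Let $\CX$ be the blow-up of $\CC\times_B\CS$ in the product of the ideals of all the subschemes
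$$(A_1+\dots+A_m)\times(A'_1+\dots+A'_n).$$
It is a projective model of $C\times S$. Where $\CC$ is smooth over $B$, these ideals are invertible and $\CX$ is smooth over $\CS$.

Near any other point, $\CC\times_B\CS$ is smooth over
$$\Lambda=R[x,x',y_1,\dots,y_s]/(xx'-\pi,\ y_1\cdots y_s-\pi),$$
where $R$ is the local ring of $B$, and the variables define the components through the point in the chosen order. Put $q_j=y_1\cdots y_j$, so that $q_0=1$ and $q_s=\pi$. Apart from repetitions and invertible ideals, our ideals are the $(x,q_j)$. Blowing up commutes with smooth base change, so we may compute over $\Lambda$.

In each local ring of the blow-up, and for each $j$, one of $x$ and $q_j$ divides the other. Since $q_0\mid x\mid q_s$, the blow-up is covered by the $s$ charts on which $q_{j-1}\mid x\mid q_j$. The ring of the $j$-th chart is $\Lambda[u,u']\subset\Lambda[1/\pi]$, where $u=x/q_{j-1}$ and $u'=q_j/x$. In it we have $x=q_{j-1}u$, $y_j=uu'$ and $x'=u'y_{j+1}\cdots y_s$. It is therefore a quotient of
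$$R[u,u',y_h\ (h\ne j)]\Big/\Big(uu'\prod_{h\ne j}y_h-\pi\Big).$$
The two rings are flat over $R$ and have the same generic fiber, so they are equal. Hence $\CX$ is strictly semistable.
\end{proof}

\section{Height pairings}\label{sec-hp}

A threefold $X$ over $K$ satisfies the \emph{Beilinson--Bloch condition} if it has a regular model $\CX$ over $B$ on which every $\alpha\in\Ch^p(X)^0$, for every $p$, has an admissible extension $\bar\alpha$.

We recall how this condition gives the pairing. Over a function field, put $\alpha^\flat=\bar\alpha$. Over a number field, homological triviality and the $\partial\bar\partial$-lemma give a current $g$ with $dd^cg+\delta_{\bar\alpha}=0$, and we let $\alpha^\flat$ be the class of $(\bar\alpha,g)$ in the arithmetic Chow group of Gillet and Soul\'e \cite{GS90}. The height pairing is the geometric or arithmetic intersection number
$$\pair{\alpha,\gamma}=\alpha^\flat\cdot\gamma^\flat,\qquad \alpha\in\Ch^p(X)^0,\quad\gamma\in\Ch^{4-p}(X)^0.$$
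Two choices of $\alpha^\flat$ differ by a vertical cycle and, over a number field, a class $(0,\eta)$ with $\eta$ a smooth form. Both pair to zero with $\gamma^\flat$, which is admissible and has zero curvature. So the pairing is well defined and bilinear. Its independence of $\CX$ is a special case of Corollary \ref{cor-alt} below.

We can now prove the main result. For $X=C\times S$ it is \cite[Theorem 5.1]{Zh21}.

\begin{thm}\label{thm-main}
Let $X=C\times S$, where the curve $C$ and the surface $S$ have strictly semistable models over $B$. More generally, let $X$ be any threefold with a strictly semistable model over $B$. Then the Beilinson--Bloch condition holds for $X$, and so the height pairing on $\Ch^*(X)^0$ exists.
\end{thm}

\begin{proof}
By Proposition \ref{prop-model}, in either case $X$ has a strictly semistable model $\CX$. Let $z$ be the closure in $\CX$ of a homologically trivial cycle. For each closed point $t\in B$, Proposition \ref{prop-loc} gives a cycle $v_t$ in the fiber $\CX_t$ such that $z+v_t$ is admissible over $t$. A smooth fiber has trivial normal bundle, so cycles in it have intersection number zero with each other, and there we may take $v_t=0$. Thus $z+\sum_tv_t$ is a finite sum, and it is admissible.
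\end{proof}

\begin{remark}
The method of \cite{Zh21, Zh22} produces extensions which are moreover homologically trivial on the components of the fibers. We prove numerical triviality, which is what the Beilinson--Bloch condition asks for. In higher dimension, K\"unnemann \cite{Ku98a, Ku98b} has treated abelian varieties with semistable reduction, among other cases, and Kahn \cite{Ka} has constructed a pairing for algebraically trivial cycles over function fields. As far as we know, the general case remains open.
\end{remark}

Finally, let $X$ be an arbitrary threefold, for instance $C\times S$ with no hypothesis on the reduction. We use alterations, following \cite[\S5]{Zh21} and the proof of \cite[Theorem 1.6.4]{Zh22}. De Jong proves the following for an integral scheme which is flat and projective over the base:
\begin{enumerate}
\item over $B$, it has a regular projective alteration \cite[Theorems 4.1 and 8.2]{dJ};
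\item over a complete discrete valuation ring, it has a projective alteration which is strictly semistable, with geometrically connected generic fiber, over a finite extension of that ring \cite[Theorem 6.5]{dJ}.
\end{enumerate}
By a \emph{regular cover} of $X$ we mean a regular integral scheme $\CX'$, flat and projective over $B$, together with a generically finite surjective $K$-morphism $f:\CX'_K\to X$. Regular covers exist by (1). Any two covers $\CX'$ and $\CX''$ are dominated by a third: apply (1) to the closure in $\CX'\times_B\CX''$ of a component of $\CX'_K\times_X\CX''_K$ dominating $X$.

\begin{cor}\label{cor-alt}
Let $(\CX',f)$ be a regular cover of a threefold $X$. For every $\alpha\in\Ch^p(X)^0$, the class $f^*\alpha$ has an admissible extension to $\CX'$. The formula
$$\pair{\alpha,\gamma}=\frac1{\deg f}\,(f^*\alpha)^\flat\cdot(f^*\gamma)^\flat$$
defines a pairing $\Ch^p(X)^0\times\Ch^{4-p}(X)^0\to\BR$ which is independent of the cover.
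\end{cor}

\begin{proof}
By the projection formula, pull-back preserves admissibility. Over a dense open subset of $B$, the variety $X$ has a smooth model to which $f$ extends. Hence $f^*\alpha$ has an extension $z$ which is admissible away from finitely many points of $B$.

At each of these points, pass to the completed local ring of $B$. This preserves regularity and does not change the closed fiber. Working with one connected component at a time, choose an alteration $h$ as in (2). On the generic fiber, $h^*z$ is a pull-back of $\alpha$ and so is homologically trivial. By Proposition \ref{prop-loc}, $h^*z+v$ is admissible for some vertical $v$. For every vertical $p$-cycle $\beta$, the projection formula gives
$$\big((\deg h)z+h_*v\big)\cdot\beta=(h^*z+v)\cdot h^*\beta=0.$$
So $z+h_*v/\deg h$ is admissible at this point, which proves the first assertion.

Pull-back along a morphism of regular covers preserves admissibility and the vanishing of curvature, and it multiplies intersection numbers by the degree of the morphism. Since any two covers are dominated by a third, the second assertion follows.
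\end{proof}

\end{document}
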